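\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cn}{\mathfrak c_n}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}
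\title[Second order asymptotics for the partition function]{Second order asymptotics for the partition function in the probabilistic approach to K\"ahler-Einstein geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Berman bounded the free energy of his random point processes on a Fano manifold $X$ from above, at level $k$, in terms of the twisted Mabuchi functional. We replace this one-sided bound by an asymptotic equality with error $o(1/k)$. It holds when $\dim X\geq2$, for every volume form and every inverse temperature $\beta>-\delta(X)$, and so covers the canonical partition function of every uniformly K-stable $X$. The coefficient of $1/k$ consists of the Mabuchi functional and a universal constant: the log-determinant per unit volume of the Bargmann-Fock kernel on a Poisson process of critical intensity.
\end{abstract}

\maketitle

\section{Introduction}

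In the probabilistic approach to K\"ahler-Einstein geometry, due to Berman \cite{B3,B4}, the K\"ahler-Einstein volume form is to be recovered from $N$ random points, whose joint density is a power of a Slater determinant. On a Fano manifold the power is negative. The total mass of the density, called the partition function, then measures how often the determinant is small. Berman \cite{B1} proved a quantitative lower bound on the partition function and asked for a converse. Here we prove bounds in both directions, which agree up to and including the first two correction terms.

\subsection{Background}

Let $X$ be a Fano manifold of dimension $n$. Metrics $\phi$ on $-K_X$ are written additively and identified with volume forms $e^{-\phi}$. Let $\cH$ be the space of smooth metrics with positive curvature $dd^c\phi=\frac{i}{2\pi}\partial\bar\partial\phi$, and let $MA(\phi)$ be the probability measure proportional to $(dd^c\phi)^n$. Fix $\psi_0\in\cH$ and an arbitrary smooth volume form $dV=e^{-\phi_0}$. Put $N=\dim H^0(X,-kK_X)$, take a basis $(s_a)$ which is orthonormal for $\int|s|^2_{k\psi_0}e^{-\psi_0}$, and set $\det S^{(k)}(x_1,\dots,x_N)=\det(s_a(x_i))$. The partition function and the Gibbs measure at inverse temperature $\beta$ are
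\[
\cZ_N(\beta)=\int_{X^N}|\det S^{(k)}|_{k\phi_0}^{2\beta/k}\,dV^{\otimes N},\qquad
\mu^{(N)}_\beta=\frac{|\det S^{(k)}|_{k\phi_0}^{2\beta/k}\,dV^{\otimes N}}{\cZ_N(\beta)} .
\]
We write $\delta_N=N^{-1}\sum\delta_{x_i}$ for the empirical measure.

Let $\cE$ be the primitive of $MA$ with $\cE(\psi_0)=0$. We normalize the twisted Mabuchi functional by
\[
\cM_\beta(\phi)=\beta\cE(\phi)+\Ent\big(MA(\phi)\,|\,\lambda_\phi\big),\qquad \lambda_\phi:=e^{\beta(\phi-\phi_0)}dV,
\]
where $\Ent$ is the relative entropy. The ordinary Mabuchi functional is $\cM:=\cM_{-1}$; it does not depend on $dV$. Let $\delta(X)$ be the stability threshold of Fujita-Odaka \cite{FO}. By Zhang \cite{Z} it is the coercivity threshold of the Ding functional. Hence, for non-zero $\beta>-\delta(X)$, the functional $\cM_\beta$ has minimizers in $\cH$, and after adding a constant they solve
\[
MA(\phi)=\lambda_\phi
\]
(see \cite{B2,BBEGZ}, and \cite{ST} for the regularity). Denote the set of minimizers so normalized by $\cK_\beta$. Coercivity and the standard a priori estimates make it compact in $C^\infty$. It is a single point if $\beta>0$ or $\beta=-1$, but in general minimizers may be neither unique nor non-degenerate.

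For $\beta>0$ the free energy $-N^{-1}\log\cZ_N(\beta)$ tends to $\inf\cM_\beta$ \cite{B3}. For $\beta=-\gamma<0$ the main result of \cite{B1} is an upper bound, valid at each level $k$. For fixed $\gamma<\delta(X)$ it yields\footnote{The logarithmic term is absent from Theorem 1.2 in the arXiv version of \cite{B1}. The proof of Proposition 2.3 there gives $(kN)^{-1}\log N!$, where $(kN)^{-1}\log N$ is printed. This does not affect the applications to stability. Theorem \ref{thm:main} shows that the term cannot be omitted.}
\begin{equation}\label{eq:berman}
-\frac1N\log\cZ_N(-\gamma)\leq\inf_\cH\cM_{-\gamma}+\gamma\frac{\log N}{k}+O(k^{-1}).
\end{equation}

\subsection{Main results}

For a finite set $Z\subset\C^n$ consider the Gram matrix of the Bargmann-Fock coherent states,
\[
\Gamma(Z)=\Big(e^{\pi(z\cdot\bar w-|z|^2/2-|w|^2/2)}\Big)_{z,w\in Z}.
\]
Let $\Pi$ be the Poisson process of intensity one on $\C^n$. For $\eta\geq0$ and $b$ a power of $2$ put
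\[
F_b(\eta)=b^{-2n}\,\E\log\det\Big(\Gamma\big(\Pi\cap[0,b)^{2n}\big)+\eta\Big).
\]
By Fischer's determinant inequality $F_b(\eta)$ decreases to a limit $F(\eta)$ as $b\to\infty$. Define
\begin{equation}\label{eq:cn}
\cn:=-F(0)=-\lim_{\eta\to0}F(\eta)\in(0,\infty].
\end{equation}
The second equality follows by exchanging two infima, and the positivity from Hadamard's inequality.

\begin{thm}\label{thm:main}
Let $n\geq2$. Then $\cn<\infty$. For every $n$-dimensional Fano manifold $X$, every volume form $dV$ and every non-zero $\beta>-\delta(X)$, as $k\to\infty$,
\[
-\frac1N\log\cZ_N(\beta)=\inf_\cH\cM_\beta-\frac\beta k\Big(\log N-\cn+\frac12\cM(\psi_0)+\frac12\min_{\cK_\beta}\cM\Big)+o\Big(\frac1k\Big).
\]
\end{thm}

Thus \eqref{eq:berman} is an equality, and its last term is determined. The range of $\beta$ is optimal up to the endpoint, since $\cZ_N(\beta)=\infty$ for $\beta<-\delta(X)$ and $k$ large \cite{FO}. In the canonical case the theorem reads as follows.

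\begin{cor}
If $\dim X\geq2$ and $X$ is uniformly K-stable, i.e.\ $\delta(X)>1$, then
\[
-\frac1N\log\cZ_N(-1)=\Big(1+\frac1{2k}\Big)\inf_\cH\cM+\frac1k\Big(\log N-\cn+\frac12\cM(\psi_0)\Big)+o\Big(\frac1k\Big).
\]
\end{cor}

The theorem includes the finiteness of $\cZ_N(\beta)$ for large $k$. So it implies that the Gibbs stability threshold equals $\delta(X)$, as conjectured in \cite{B4,B1} (see also \cite{XZ}). This leading order information is obtained in Section \ref{sec:leading}, as a preliminary step. The main work concerns the term of order $1/k$.

\subsubsection{Outline of the proof of Theorem \ref{thm:main}}

Relative to a minimizer $\phi$, the Gibbs measure is proportional to $(\det G)^{\beta/k}MA(\phi)^{\otimes N}$, where $G$ is the matrix of values of the Bergman kernel at the $N$ points. For fixed $\eta>0$ the quantity $N^{-1}\log\det(G+\eta)$ is local and tends to $F(\eta)$. The difficulty is to let $\eta\to0$ uniformly in $k$, because the points have exactly the critical density.

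We do not estimate the small eigenvalues of $G$ directly. Replacing $k\phi$ by $k\phi+h$ changes $\det G$ by an explicit factor, but it changes the individual eigenvalues a great deal. Using balanced metrics on the spaces of sections vanishing at most of the points, we construct a weight $h$, depending on the configuration, for which the small eigenvalues are negligible and whose Dirichlet energy is bounded (Proposition \ref{prop:weight}). The weight is then removed by convexity. This yields a lower bound for the mean of $\log\det G$ under very general laws, in terms of their entropy (Proposition \ref{prop:entropy}). The theorem follows after conditioning on finitely many moments of $\delta_N$.

\subsection{Comparison with earlier work}

The one-sided estimate of \cite{B1} has been adapted to manifolds with automorphisms in \cite{ABS}, and there is a coupled version of its application to stability in \cite{AN}. Log Fano curves are treated in \cite{B5}. In the determinantal case $\beta=k$ the partition function is a Gram determinant, and its expansion follows from that of the Bergman kernel \cite{D1,Kl,Eu}. The appearance of the Mabuchi functional at second order goes back to Donaldson \cite{D1}. For Coulomb gases, expansions with a universal constant defined by an infinite system are due to Lebl\'e-Serfaty \cite{LS}; for partition functions of Coulomb and logarithmic gases at mean-field temperature see \cite{WZ,DRG}. Those works rely on a pair interaction, which is not available for $n\geq2$.

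Several of our tools are borrowed. Lemma \ref{lem:Lambda}(a) is a quantitative form of \cite[Lemma 7.7]{BBGZ}. Lemma \ref{lem:tail} is in the spirit of the effective openness theorems of Berndtsson and Guan-Zhou \cite{Bo,GZ}. Metrics balanced with respect to a fixed measure come from \cite{BLY,D2}; they were recently combined with covering numbers and determinantal sampling by Hisamoto \cite{Hi}. The union bound in Lemma \ref{lem:regular} is of the kind used for $\eps$-nets \cite{HW}.

\subsection{Outlook}

We obtain no rate in the term $o(1/k)$ and no closed formula for $\cn$. Unlike the inequality in \cite{B1}, our result says nothing about a fixed level $k$. The endpoint $\beta=-\delta(X)$ is not treated, and neither is the Riemann sphere. There $N/k$ is bounded, so that macroscopic fluctuations contribute at order $1/k$, and two sums which converge in our proof diverge logarithmically.

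\section{Setup and preliminary estimates}

\subsection{Setup}

Fix $\beta$ as in Theorem \ref{thm:main}. Let $\cB\subset\cH$ be a bounded $C^l$-neighbourhood of $\cK_\beta\cup\{\psi_0\}$ on which the curvature is uniformly positive. Here $l$ is so large that the Bergman kernel asymptotics used below \cite{DLM} are uniform on $\cB$. Constants $C,c>0$ may change from line to line. Unless otherwise indicated they depend only on $X,\psi_0,dV,\beta$ and $\cB$. The level $k$ is always large.

Given $\phi\in\cB$ write $\mu=MA(\phi)$ and $|s|=|s|_{k\phi}$, and let $\|\cdot\|_p$ be the norm of $L^p(\mu)$. \emph{Distances, gradients, Hessians and the heat semigroup $P_t=e^{t\Delta}$ refer to the rescaled K\"ahler metric $k\,dd^c\phi$.} Its volume form is $(1+O(1/k))N\mu$, and its diameter is of order $\sqrt k$. Let $\PSH$ be the set of functions $u$ such that $k\phi+u$ is plurisubharmonic (psh). The positivity of the $\alpha$-invariant gives
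\begin{equation}\label{eq:alpha}
\int e^{c(\sup u-u)/k}d\mu\leq C,\qquad u\in\PSH.
\end{equation}

\subsubsection{Weights}

Let $\cC_A$ be the set of smooth functions $h$ with $|\nabla^2h|\leq A$. Equivalently, the Hessian of $h/k$ is bounded by $A$ in the unscaled metric. In particular the oscillation of $h$ is at most $CAk$. In real dimension $2n$ a ball in $C^2$ has a uniform $\eps$-net with $\exp(C\eps^{-n})$ elements \cite{KT}. As $N$ is comparable to $k^n$, this means that for each $m\geq1$
\begin{equation}\label{eq:net}
\text{$\cC_A/\mathbb R$ has a uniform $CA(N/m)^{1/n}$-net with at most $e^m$ elements.}
\end{equation}

A weight $h$ defines the Hermitian form $H_h(s)=N\int|s|^2e^{-h}d\mu$ on $H^0(X,-kK_X)$. Put $\Lambda(h)=\log\det(H_h/H_0)$. The Bergman function of a subspace $W$ is
\[
B^h_W(y)=\sup_{0\neq s\in W}|s(y)|^2e^{-h(y)}/H_h(s).
\]
It increases with $W$. We omit $W$ when it is the whole space, and $h$ when $h=0$. If $\mathrm{Scal}$ denotes the trace of the Ricci form of $dd^c\phi$, normalized to have mean $n$, then
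\begin{equation}\label{eq:bergman}
B=1+\frac{\mathrm{Scal}-n}{2k}+O(k^{-2})\ \text{ in }C^2,\qquad B^h\leq CA^n\ \text{ for }h\in\cC_A,\ A\geq1.
\end{equation}
The second bound is the submean inequality on a ball of radius $A^{-1/2}$, on which $k\phi+h$ is pluriharmonic up to a bounded error.

\subsubsection{Determinants}

For $x\in X^N$ and an $H_h$-orthonormal basis $(e_a)$ set
\[
G^h_{ij}=\sum_ae_a(x_i)\overline{e_a(x_j)}\,e^{-(h(x_i)+h(x_j))/2},\qquad G=G^0,\qquad f=\log\det G,
\]
using unit frames at the points $x_i$. Then
\begin{equation}\label{eq:gauge}
f=\log\det G^h+\Lambda(h)+\sum_ih(x_i).
\end{equation}
By Hadamard's inequality all principal minors of $G$ are at most $C^N$. In particular $f\leq CN$.

Let $(e_a)$ be an $H_h$-orthonormal basis of an $m$-dimensional subspace $W$, let $y\in X^m$, and let $W_i\subset W$ consist of the sections vanishing at $y_1,\dots,y_{i-1}$. Gram-Schmidt orthogonalization gives
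\begin{equation}\label{eq:GS}
|\det e_a(y_i)|^2\,e^{-\sum h(y_i)}=\prod_{i=1}^mB^h_{W_i}(y_i).
\end{equation}
We combine this with \emph{backward integration}: if $g_i(y_1,\dots,y_i)\geq0$, and $\int g_i(y_1,\dots,y_{i-1},\cdot)\,d\lambda\leq M$ for all $i$ and all $y\in E\subset X^m$, then $\int_E\prod g_i\,d\lambda^{\otimes m}\leq M^m$. To see this, replace $g_i$ by zero where the $i$th condition fails, and integrate over $y_m,\dots,y_1$ in turn.

\begin{lem}\label{lem:change}
Put $\cA(\phi)=\frac12(\cM(\phi)+\cM(\psi_0))$. Uniformly in $\phi\in\cB$,
\[
|\det S^{(k)}|^{2\beta/k}_{k\phi_0}dV^{\otimes N}
=\exp\Big(-N\beta\cE(\phi)+\frac{\beta N}k\big(\log N+\cA(\phi)+o(1)\big)\Big)\,e^{\beta f/k}\lambda_\phi^{\otimes N},
\]
where $o(1)$ does not depend on $x$.
\end{lem}

\begin{proof}
Let $L(\phi)=N^{-1}\log\det\big(\int\langle s_a,s_b\rangle_{k\phi}MA(\phi)\big)$. Then $|\det S^{(k)}|^2_{k\phi}=N^Ne^{NL(\phi)+f}$, so we must show that $L=-k\cE+\cA+o(1)$. By \eqref{eq:bergman},
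\[
dL(\dot\phi)=\int\big(-k\dot\phi+\tr_{dd^c\phi}dd^c\dot\phi\big)B\,d\mu=-k\,d\cE(\dot\phi)+\tfrac12d\cM(\dot\phi)+O(1/k),
\]
since $d\cM(\dot\phi)=-\int\dot\phi\,(\mathrm{Scal}-n)\,d\mu$. Deforming the measure from $e^{-\psi_0}$ to $MA(\psi_0)$, with the metric $\psi_0$ fixed, gives in the same way $L(\psi_0)=\Ent(MA(\psi_0)|e^{-\psi_0})+o(1)=\cM(\psi_0)+o(1)$. Now integrate from $\psi_0$ to $\phi$.
\end{proof}

\subsection{Two inequalities for $\Lambda$}

For $u\in L^1(\mu)$ put
\[
I(u)=\inf_{v\in C^\infty}\big(\|u-v\|_1+\|\nabla v\|_2^2\big).
\]
By \eqref{eq:alpha}, $I\leq Ck$ on $\PSH$. For smooth $u\in\PSH$ write $\cE_k(u)=k(\cE(\phi+u/k)-\cE(\phi))$ and $J(u)=\int u\,d\mu-\cE_k(u)$. The usual expression of Aubin's functional as a sum of mixed Dirichlet integrals shows that $J(u)\geq c\|\nabla u\|_2^2$.

\begin{lem}\label{lem:Lambda}
\emph{(a)} For any weight $h$ the function $u_h=h+\log B^h\in\PSH$ satisfies
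\[
\Lambda(h)/N+\int u_h\,d\mu\geq(1-C/k)J(u_h)-C.
\]
Consequently, if $h\in\cC_A$ and $A\geq1$, then
\begin{equation}\label{eq:coercive}
\Lambda(h)/N+\int h\,d\mu\geq cI(h)-C\log(2A).
\end{equation}
\emph{(b)} If $h\in\cC_a$ with $a$ sufficiently small, then $\Lambda(h)/N+\int h\,d\mu\leq C\|\nabla h\|_2^2+C/k$.
\end{lem}

\begin{proof}
(a) Take an $H_0$-orthonormal basis $(e_a)$ such that $(e^{\ell_a/2}e_a)$ is $H_h$-orthonormal. Adding a constant to $h$, assume $\max\ell_a=0$. The functions $w_t=\log\sum e^{t\ell_a}|e_a|^2$ form a subgeodesic from $\log B$ to $u_h$, so $\cE_k(w_t)$ is convex in $t$. We have $\dot w_0\leq0$ and $\int\dot w_0B\,d\mu=-\Lambda(h)/N$. Moreover $MA(\phi+w_0/k)\leq(1+C/k)B\mu$ by \eqref{eq:bergman}. Therefore
\[
\cE_k(u_h)\geq-(1+C/k)\Lambda(h)/N-C.
\]
Also $\int u_h\,d\mu\geq-Ck$ by \eqref{eq:alpha}, since $u_h\geq\log|e_a|^2$ for some $a$. These two bounds give the first inequality. Then \eqref{eq:coercive} follows by taking $v=u_h$ in the definition of $I(h)$, because $h-u_h\geq-C\log(2A)$.

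(b) Let $(e_a)$ be $H_{th}$-orthonormal, where $0\leq t\leq1$. The second derivative of $\Lambda(th)$ is the sum of the squared distances from the sections $he_a$ to the space of holomorphic sections. By H\"ormander's estimate it is at most $CN\int|\nabla h|^2B^{th}d\mu\leq CN\|\nabla h\|_2^2$. The first derivative at $t=0$ is $-N\int hB\,d\mu$. Finally $|\int h(B-1)d\mu|\leq Ck^{-1/2}\|\nabla h\|_2$, by \eqref{eq:bergman} and the Poincar\'e inequality.
\end{proof}

\subsection{Majorants with bounded Hessian}

\begin{lem}\label{lem:whitney}
There is a constant $A_1$ such that, for all $A\geq A_1$ and $u\in\PSH$, some $h\in\cC_A$ satisfies
\[
h\geq u,\qquad\int(h-u)\,d\mu\leq CA^{-1/(n+1)}(1+I(u)),\qquad\|\nabla h\|_2^2\leq CA^2(1+I(u)).
\]
\end{lem}

\begin{proof}
Choose $v$ such that $g=|u-v|+|\nabla v|^2$ has $\int g\,d\mu\leq1+I(u)\leq Ck$. Call a ball of radius $r$ \emph{heavy} if the integral of $g$ over it, with respect to $N\mu$, is at least $Mr^{2n+2}$. Heavy balls have radius at most $CM^{-1/(2n+2)}\sqrt k$. Fix the constant $M$ so large that all the balls below lie in nearly isometric holomorphic charts. Set
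\[
\rho(y)=\max\Big(1,\ \sup_{B(z,r)\text{ heavy}}\big(2r-d(y,z)\big)\Big).
\]
This function is $1$-Lipschitz, and $B(y,\rho(y))$ is never heavy. By Vitali's lemma there are disjoint heavy balls $B(z_i,r_i)$ such that $\rho\leq\max(1,\sup_i4r_i1_{B(z_i,10r_i)})$. Hence
\begin{equation}\label{eq:rho}
\int\rho^2d\mu\leq C(1+I(u)).
\end{equation}

Let $D=B(y,\rho)$ with $\rho=\rho(y)$, and let $u_D$ be the mean of $u$ on $D$. Since $D$ is not heavy, the Poincar\'e inequality bounds the mean of $|u-u_D|$ by $C\rho^2$. In coordinates centred at $y$ the function $u+C|z|^2$ is psh, and so its Laplacian has mass at most $C\rho^{2n}$ on $\frac34D$. Mollify it radially at scale $\xi\rho$, with $\xi$ small, and subtract $C|z|^2$. On $\frac12D$ this gives a function $h_D\geq u$ such that $h_D-u$ has mean at most $C\xi^2\rho^2$ and
\[
|\nabla^j(h_D-u_D)|\leq C\xi^{-2n-j}\rho^{2-j},\qquad j=0,1,2.
\]
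Take a cover of $X$, of bounded overlap, by balls $\frac1{10}D_i$ of this kind, and a subordinate partition of unity with $|\nabla^j\chi_i|\leq C\rho^{-j}$. Intersecting balls have comparable radii, and the corresponding means $u_{D_i}$ differ by at most $C\rho^2$. So $h=\sum\chi_ih_{D_i}\geq u$ satisfies
\[
|\nabla^2h|\leq C\xi^{-2n-2},\qquad|\nabla h|\leq C\xi^{-2n-1}\rho,\qquad\int(h-u)\,d\mu\leq C\xi^2\int\rho^2d\mu.
\]
Choose $\xi$ with $C\xi^{-2n-2}=A$ and use \eqref{eq:rho}.
\end{proof}

\subsection{Fluctuations of the empirical measure}

Write $\nu_j=N^{-1}\sum_{i\leq j}(\delta_{x_i}-\mu)$ and $\nu=\nu_N=\delta_N-\mu$. We identify $P_t\nu_j$ with its density with respect to $\mu$. Let $\varrho(y)=\min(y^2,|y|)$, so that $\varrho(y+y')\leq4\varrho(y)+4\varrho(y')$. For $T\geq1$ put
\[
\Xi_T(\nu_j)=\int_T^\infty\!\!\int\varrho(P_t\nu_j)\,d\mu\,dt,\qquad\Xi_T=\Xi_T(\nu),\qquad\Xi=\Xi_1.
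\]
Note that $\Xi\leq2T+\Xi_T$. For a probability measure $Q$ on $X^N$ put $\mathsf s(Q)=N^{-1}\Ent(Q|\mu^{\otimes N})$.

\begin{lem}\label{lem:fluct}
\emph{(a)} If $h\in\cC_A$ and $0<\kappa\leq1/A$, then $\|h-P_Th\|_\infty\leq CAT$ and
\[
|\langle P_Th,\nu_j\rangle|\leq\kappa\|\nabla h\|_2^2+C\kappa^{-1}\Xi_T(\nu_j).
\]
\emph{(b)} The average of $\Xi_1(\nu_j)$ over all orderings of a given configuration is at most $C(j/N)(1+\Xi)$.

\noindent\emph{(c)} For any $Q$, any bounded function $g$, and $T/k\leq\sigma\leq1$,
\begin{gather}
\E_Q\langle g,\nu\rangle^2\leq C\|g\|_\infty^2\big(\mathsf s(Q)+1/N\big),\label{eq:hoeffding}\\
\E_Q\Xi_T\leq C\big(T^{1-n}+\sigma k\,\mathsf s(Q)+k\,\E_Q\|P_{\sigma k}\nu\|_2^2\big).\label{eq:EXi}
\end{gather}
\end{lem}

\begin{proof}
(a) We have $|\Delta P_th|\leq CA$, which gives the first bound. Moreover
\[
\langle P_Th,\nu_j\rangle=-2\int_0^\infty\!\!\int(\Delta P_th)(P_{T+t}\nu_j)\,d\mu\,dt,\qquad2\int_0^\infty\|\Delta P_th\|_2^2\,dt=\|\nabla h\|_2^2.
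\]
Now use $|ay|\leq\kappa a^2+C\kappa^{-1}\varrho(y)$, valid for $|a|\leq CA$.

(b) Let $m(t)=N^{-1}\sup_y\|P_t(\delta_y-\mu)\|_2^2$. The heat kernel bound and the spectral gap give $m(t)\leq Ct^{-n}$ for $t\leq k$, and $m(t)\leq CN^{-1}e^{-ct/k}$ for $t\geq k$. Since $n\geq2$, it follows that $\int_1^\infty m(t)dt\leq C$. Put $\theta=j/N$. The variance bound for sampling without replacement shows that the average of $\|P_t(\nu_j-\theta\nu)\|_2^2$ is at most $\theta m(t)$. It remains to note that $\varrho(\theta y)\leq\theta\varrho(y)$.

(c) By Hoeffding's inequality, $\exp(cN\langle g,\nu\rangle^2/\|g\|^2_\infty)$ has bounded mean under $\mu^{\otimes N}$. So \eqref{eq:hoeffding} follows from the Gibbs variational principle.

Let $q_i$ be the conditional law of $x_i$ given $x_1,\dots,x_{i-1}$, and let $\bar q=N^{-1}\sum q_i$. Orthogonality of martingale differences gives $\E_Q\|P_t(\delta_N-\bar q)\|_2^2\leq m(t)$. Since $\varrho(y-1)\leq C(y\log y-y+1)$, convexity and the chain rule for the entropy give
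\[
\E_Q\int\varrho\big(P_t(\bar q-\mu)\big)d\mu\leq C\,\E_Q\Ent(\bar q|\mu)\leq C\,\mathsf s(Q).
\]
Integrate these two bounds over $T\leq t\leq\sigma k$. By the spectral gap, the range $t\geq\sigma k$ contributes at most $Ck\|P_{\sigma k}\nu\|_2^2$ to $\Xi_T$.
\end{proof}

\subsection{The regularized determinant}

Call an event in $X^N$ \emph{exceptional} if its $\mu^{\otimes N}$-probability is at most $e^{-c'N}$ for large $k$, where $c'>0$ may depend on the auxiliary parameters, but not on $k$ or $\phi$.

\begin{lem}\label{lem:local}
Given $\eta,\eps>0$ there is $T_0$ such that, for each fixed $T\geq T_0$, the following hold outside an exceptional event:

\emph{(a)} $|N^{-1}\log\det(G+\eta)-F(\eta)|\leq\eps$;

\emph{(b)} $N^{-1}\log\det(G^{P_Tg}+\eta)\leq F(\eta)+\eps$ for all $g\in\cC_1$ with $\|\nabla g\|_2\leq1$.
\end{lem}

\begin{proof}
Fix a large $b$. Up to a set of measure $o(1)$, we partition $X$ into cells $U_\alpha$ with the following property. Each cell is the cube $[0,b)^{2n}$ in a holomorphic chart in which, for a suitable trivialization, $k\phi\to\pi|z|^2$ and $N\mu$ tends to Lebesgue measure, locally uniformly and uniformly in $\alpha$. To do so, tile fixed coordinate patches by cubes of unscaled side $k^{-1/4}$, normalize the metric at the centre of each by a linear map, and tile again.

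Let $n_\alpha$ be the number of points in $U_\alpha$, let $\Gamma_\alpha$ be their Bargmann-Fock matrix, and let $n'$ be the number of points in no cell. Put
\[
Y=\sum_\alpha\log\det(\Gamma_\alpha+\eta),\qquad\Sigma_M=n'+\sum_\alpha(n_\alpha-M)_+.
\]
The points in a cell converge in law to a Poisson process. So $\E Y/N\to F_b(\eta)$, and $\limsup_k\E\Sigma_M/N\to0$ as $M\to\infty$. By the Schur complement formula, moving one point changes $Y$ and $\log\det(G+\eta)$ by at most a constant $C_\eta$. It changes $\Sigma_M$ by at most $2$. By McDiarmid's inequality \cite{M}, a deviation of order $N$ from the mean is exceptional for each of these three quantities.

(a) The reproducing property gives $\E\sum_{i\neq j}|G_{ij}|^2=N-1$. On each cell the Bergman kernel converges to the Bargmann-Fock kernel \cite{DLM}. Since $\int e^{-\pi|z|^2}=1$, the pairs lying in a common cell account for all of this sum except $N(\eps_b+o(1))$, where $\eps_b\to0$ as $b\to\infty$. Let $G'$ be the direct sum of the $\Gamma_\alpha$ and the identity matrix of size $n'$. In suitable frames we get $\E\|G-G'\|^2_{HS}\leq N(\eps_b+o(1))$. Now (a) follows from
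\[
|\log\det(G+\eta)-\log\det(G'+\eta)|\leq\eta^{-1}\sqrt N\,\|G-G'\|_{HS}.
\]

(b) Let $\zeta=P_Tg$. The heat semigroup is bounded on $C^2$, so $|\nabla^2\zeta|\leq C$. Bochner's formula gives $\|\nabla^2\zeta\|_2^2\leq C(1/T+1/k)$. The same bounds hold for the coordinate Hessians, as the Christoffel symbols are $O(k^{-1/2})$.

Given $\eps_1>0$, take a ball $D\subset\C^n$ so large that, on the cube, the Bergman function of $L^2(D,e^{-\pi|z|^2})$ is at most $1+\eps_1$. The corresponding matrix $\Gamma^D_\alpha$ satisfies $\Gamma^D_\alpha\geq\Gamma_\alpha$ and $\tr(\Gamma^D_\alpha-\Gamma_\alpha)\leq\eps_1n_\alpha$. Call a cell good if, in its chart, $\zeta$ is within $\eps_1$ of an affine function on $D$. Affine functions are pluriharmonic. So restricting sections to $D$ shows that the block of $G^\zeta$ belonging to a good cell is at most $e^{3\eps_1}\Gamma^D_\alpha$, in suitable frames.

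By the Arzel\`a-Ascoli theorem, for any other cell the $L^2$-norm of the Hessian of $\zeta$ on $D$ is bounded below in terms of $\eps_1$ and $D$. Hence there are at most $C_{\eps_1,D}N(1/T+1/k)$ such cells. Apply Fischer's inequality, using the bound $B^\zeta\leq C$ at the points outside good cells. This gives
\[
\log\det(G^\zeta+\eta)\leq Y+C_\eta\big(\eps_1N+\Sigma_M+MC_{\eps_1,D}N(1/T+1/k)\big).
\]
Choose $b,\eps_1,M$ and $T_0$, in this order.
\end{proof}

\section{The leading order at negative temperature}\label{sec:leading}

In this section $\beta=-\gamma$ with $0<\gamma<\delta(X)$. We take $\phi=\psi_0$ and put $\lambda=\lambda_{\psi_0}$.

\begin{prop}\label{prop:leading}
For large $k$ we have $\cZ_N(\beta)<\infty$. The $\mu^{(N)}_\beta$-probability of each of the following events tends to one:

\emph{(a)} $\delta_N$ lies in a given weak neighbourhood of $MA(\cK_\beta)$;

\emph{(b)} the event $\cF$ that, for each $i$, the section $s$ which vanishes at all $x_j$ with $j\neq i$, normalized by $\sup|s|=1$, satisfies
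\[
\int|s|^{-2q\gamma/k}d\lambda\leq C^q,\qquad q:=\log N.
\]
\end{prop}

We first show that a volume bound at a single level controls the entire lower tail. Let $\B$ be the unit ball in $\C^n$.

\begin{lem}\label{lem:tail}
Let $0<p<p'$. There is $C=C(n,p,p')$ with the following property. Let $\Phi\leq0$ be a positive multiple of the logarithm of the modulus of a non-zero holomorphic function on $\B^N$. If $\vol\{\Phi<-\ell\}\leq e^{-p'\ell-CN}$ for some $\ell\geq0$, then $\int_{(\B/2)^N}e^{-p\Phi}\leq e^{p\ell+CN}$.
\end{lem}

\begin{proof}
Let $V=\vol\{\Phi<-\ell\}$ and $g(y)=py+(p'-p)\log(1+e^y)$. Let $\chi$ be a cut-off function which vanishes on $(-\infty,-1]$ and equals $1$ on $[0,\infty)$. The complex Hessian of $\varphi=g(\Phi+\ell)+|z|^2$ dominates $g''(\Phi+\ell)\,i\partial\Phi\wedge\bar\partial\Phi$. So H\"ormander's theorem \cite{Ho}, applied on the pseudoconvex set $\{\Phi>-\infty\}$, gives a function $w$ such that $H=\chi(\Phi+\ell)-w$ is holomorphic and
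\[
\int|w|^2e^{-\varphi}\leq C'V,
\]
with $C'$ independent of $N$. As $\varphi\leq p'\ell+C'N$, we get $\int|H-1|^2\leq e^{p'\ell+C''N}V$. In particular $H$ extends to $\B^N$. If $C$ is large, the submean inequality now gives $|H|\geq1/2$ on $(\B/2)^N$. On $\{\Phi<-\ell-1\}$ we have $H=-w$ and $\varphi\leq p(\Phi+\ell)+C'N$, which bounds the integral over this set. On its complement the bound is trivial.
\end{proof}

For $v$ such that $\psi_0+v$ is psh of finite energy, abbreviate $\cE(v)=\cE(\psi_0+v)$ and put
\[
\cG^p(v)=-p\,\cE(v)-\log\int e^{-pv}d\lambda.
\]
We use the following known facts.
\begin{itemize}
\item $\cG^p$ is bounded below for $0<p<\delta(X)$ \cite{Z}.
\item $\inf\cG^\gamma=\inf\cM_\beta$, and the minimizers of $\cG^\gamma$ are the elements of $\cK_\beta-\psi_0$, up to constants \cite{B2,ST}.
\item $\cE$ is upper semicontinuous in $L^1$, and the sets $\{|\int v\,d\mu|\leq C,\ \cE(v)\geq-R\}$ are compact. If $\psi_0+v_j$ is psh and $v_j\to v$ in $L^1$, with $v$ of finite energy, then $e^{-v_j}\to e^{-v}$ in every $L^p$ \cite{DK,BBEGZ}.
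\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:leading}]
\emph{Step 1: a finite decomposition.} Consider the functions $v=k^{-1}\log|s|^2$ with $\sup v=0$. Let $\cU_h$ be the set of those with $v\leq h/k$ and $\int(h/k-v)d\mu\leq k^{-c}$. Apply Lemma \ref{lem:whitney} with $A=k^{1/8}$, and then \eqref{eq:net} with $m=Nk^{-1/2}$, adding integer constants to the elements of the net. For $c$ small we obtain at most $\exp(2Nk^{-1/2})$ weights $h\in\cC_A$ whose sets $\cU_h$ are non-empty and cover all such $v$. Put $v_h=u_h/k$. For $v\in\cU_h$ we have $kv-\log N\leq u_h\leq h+C\log k$. Hence
\begin{equation}\label{eq:close}
\|v-v_h\|_1\leq Ck^{-c},\qquad\Big|\int v_h\,d\mu\Big|\leq C,\qquad\cE(v_h)\leq C.
\end{equation}

Let $v_x$ come from the section vanishing at $x_1,\dots,x_{N-1}$, and let $E_h=\{x:v_x\in\cU_h\}$. By \eqref{eq:gauge} and \eqref{eq:GS}, $e^f=e^{\Lambda(h)}\prod(e^hB^h_{W_i})(x_i)$. The section in question belongs to every $W_i$. So on $E_h$ we have $e^hB^h_{W_i}\geq e^{kv_x}/N$ everywhere on $X$. Backward integration and Lemma \ref{lem:Lambda}(a) give, for $p>0$ and continuous $\chi$,
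\begin{equation}\label{eq:piece}
\int_{E_h}e^{-pf/k+\sum\chi(x_i)}d\lambda^{\otimes N}\leq\Big(e^{p(1-C/k)\cE(v_h)+Cp\log k/k}\sup_{v\in\cU_h}\int e^{-pv+\chi}d\lambda\Big)^N.
\end{equation}

Let $E^R$ be the union of the $E_h$ with $\cE(v_h)<-R$. Take $\chi=0$ and $p$ small, and use \eqref{eq:alpha} and $f\leq CN$. This gives
\begin{equation}\label{eq:ER}
\lambda^{\otimes N}(E^R)\leq e^{N(C-cR)}.
\end{equation}
Suppose instead that $\cE(v_h)\geq-R$, with $R$ fixed. By \eqref{eq:close} and the third fact above, $e^{-v_h}$ and the functions $e^{-v}$, $v\in\cU_h$, are bounded in any given Lebesgue space for $k$ large. By H\"older's inequality the supremum in \eqref{eq:piece} is then at most $(1+k^{-c})\int e^{-pv_h+\chi}d\lambda$, after decreasing $c$. So, for $k$ large depending on $R,p,\chi$,
\begin{equation}\label{eq:piece2}
\int_{E_h}e^{-pf/k+\sum\chi(x_i)}d\lambda^{\otimes N}\leq e^{-N(\cG^p(v_h)-k^{-c})}\Big(\frac{\int e^{\chi-pv_h}d\lambda}{\int e^{-pv_h}d\lambda}\Big)^N.
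\end{equation}

\emph{Step 2: the tail.} Fix $\gamma<p<p'<p''<\delta(X)$. Given $t>0$, use \eqref{eq:ER} with $R$ large, and \eqref{eq:piece2} with the exponent $p''$. For $k$ large depending on $t$ we get
\[
\lambda^{\otimes N}\{f/k<-tN\}\leq e^{N(C-p''t)},
\]
with $C$ independent of $t$. Cover $X^N$ by $C^N$ products of coordinate balls $\B/2$. On each corresponding $\B^N$ we have $f/k=\Phi+O(N)$, with $\Phi$ as in Lemma \ref{lem:tail}. For a large fixed $t$ the lemma applies, with $\ell=(t+C)N$, and gives
\begin{equation}\label{eq:moment}
\int e^{-pf/k}d\lambda^{\otimes N}\leq e^{CN}.
\end{equation}
In particular $\cZ_N(\beta)<\infty$.

\emph{Step 3: proof of (a).} Apply Lemma \ref{lem:change} at $\psi_0$ and at a point of $\cK_\beta$, using Hadamard's bound at the latter. This gives
\[
\int e^{-\gamma f/k}d\lambda^{\otimes N}\geq\exp\big(-N\inf\cG^\gamma-CN\log k/k\big).
\]
By \eqref{eq:ER}, \eqref{eq:moment} and H\"older's inequality we can fix $R$ such that $\mu^{(N)}_\beta(E^R)\leq e^{-N}$. Now sum \eqref{eq:piece2} over $h$. After decreasing $c$ we find that, with probability $1-o(1/N)$, the configuration lies in some $E_h$ with
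\begin{equation}\label{eq:almostmin}
\cE(v_h)\geq-R,\qquad\cG^\gamma(v_h)\leq\inf\cG^\gamma+k^{-c}.
\end{equation}
Let $\mu_h$ be the probability measure proportional to $e^{-\gamma v_h}\lambda$. Any limit point of such functions $v_h$ minimizes $\cG^\gamma$. So the measures $\mu_h$ approach $MA(\cK_\beta)$, uniformly in $h$. Apply \eqref{eq:piece2} to small multiples of $\pm\chi$ and use Chebyshev's inequality. It follows that $E_h\cap\{|\langle\chi,\delta_N-\mu_h\rangle|>\eps\}$ has probability at most $e^{-c'N}$, with $c'=c'(\chi,\eps)>0$. This proves (a).

\emph{Step 4: proof of (b).} Let $h$ satisfy \eqref{eq:almostmin}, and solve $MA(\psi_0+w)=\mu_h$ with $\int w\,d\mu=\int v_h\,d\mu$. The density of $\mu_h$ is bounded in $L^2$, so $w$ is bounded in a H\"older space \cite{Ko}. Jensen's inequality gives
\[
k^{-c}\geq\cG^\gamma(v_h)-\cG^\gamma(w)\geq\gamma\Big(\cE(w)-\cE(v_h)+\int(v_h-w)\,d\mu_h\Big).
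\]
The last bracket is Aubin's $J$-functional of $v_h$, based at $w$. On sets of bounded energy a positive power of it controls the unscaled Dirichlet integral of $v_h-w$ \cite[Lemma 1.9]{BBEGZ}. Together with \eqref{eq:close} this gives $\|v_x-w\|_1\leq Ck^{-c_1}$ on $E_h$, for some $c_1>0$.

Now cover $X$ by balls of unscaled radius $k^{-c_1/4n}$. By the H\"older bound on $w$, on each of them $v_x$ differs in mean by at most $Ck^{-c_2}$ from a bounded constant, where $0<c_2\leq c_1/2n$. Subtract this constant, multiply by $k^{c_2}$ and rescale to the unit ball. After adding $C|z|^2$ we obtain an $L^1$-bounded family of psh functions. Such a family has a uniform exponent of integrability on the half ball. Hence $\int e^{-pv_x}d\lambda\leq C^p$ for $1\leq p\leq ck^{c_2}$, and in particular for $p=q\gamma$. By symmetry and a union bound over $i$, (b) follows.
\end{proof}

\section{The lower bound on the determinant}

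From now on $\phi\in\cB$ is arbitrary, and all estimates are uniform in $\phi$.

\subsection{Regular configurations}

Assume $\det G\neq0$. For $S\subset\{1,\dots,N\}$ let $W(S)$ be the space of sections vanishing at all $x_i$ with $i\notin S$. It has dimension $|S|$. Given an $H_h$-orthonormal basis $(e_a)$ of $W(S)$, set
\[
D_h(S)=-\log\big|\det(e_a(x_i))_{i\in S}\big|^2+\sum_{i\in S}h(x_i).
\]
By \eqref{eq:GS}, $e^{D_h(S)}\det G^h$ is the principal minor of $G^h$ on the complement of $S$, and
\begin{equation}\label{eq:increment}
D_h(S)-D_h(S\setminus\{i\})=-\log B^h_{W(S)}(x_i),\qquad i\in S.
\end{equation}

Write $S_j=\{1,\dots,j\}$. For a function $w$ let $w^*(p)=\inf\{y:\mu(w>y)\leq p\}$. With constants $c_0,C_0$ to be fixed in the next lemma, put
\[
p_m=c_0m/N\ \text{ if }m\geq\log^2N,\qquad p_m=e^{-\log^3N}\ \text{ otherwise.}
\]
Call $x$ \emph{well ordered} if $\det G\neq0$ and the following holds. For all $j\geq0$, all $S$ disjoint from $S_j$ with $m=|S|\geq1$, all $A\in[1,N]$ and all $h\in\cC_A$, the function $w=-\log B^h_{W(S_j\cup S)}$ satisfies
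\begin{equation}\label{eq:regular}
\min_{i\in S}w(x_i)\leq w^*(p_m)+C_0A(N/m)^{1/n}.
\end{equation}
Let $\Omega_\phi$ be the set of configurations for which at least half of the orderings are well ordered.

\begin{lem}\label{lem:regular}
For suitable $c_0,C_0$ and every $d>0$ we have $\mu^{\otimes N}(\Omega_\phi^c)=O(N^{-d})$. If $\beta<0$, then also $\mu^{(N)}_\beta(\cF\setminus\Omega_\phi)=O(N^{-d})$.
\end{lem}

\begin{proof}
Condition on the points $x_i$ with $i\notin S$, and let $Y\subset X$ depend only on these. We claim that the conditional Gibbs probability of $\cF\cap\{x_i\in Y\text{ for all }i\in S\}$ is at most
\begin{equation}\label{eq:conditional}
\big(C\mu(Y)^{1-1/q}\big)^m.
\end{equation}
Let $\mathsf d(y)=|\det e_a(y_i)|^2$ for an $H_0$-orthonormal basis of $W(S)$. Since $\mathsf d\leq C^m$, the conditional density with respect to $\mu^{\otimes m}$ is at most $C^m\mathsf d^{-\gamma/k}$. In the factorization \eqref{eq:GS} of $\mathsf d$, each $W_i$ contains the section vanishing at all the $N$ points except $y_m$. So on $\cF$ we have $\int B_{W_i}^{-q\gamma/k}d\mu\leq C^q$ for all $i$. Backward integration gives $\int_\cF\mathsf d^{-q\gamma/k}d\mu^{\otimes m}\leq C^{qm}$, and H\"older's inequality proves the claim. For $\mu^{\otimes N}$ the bound \eqref{eq:conditional} is trivial, without $\cF$.

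The function $w$ is $2$-Lipschitz in $h$ for the uniform norm, and is unchanged when a constant is added to $h$. So it suffices to verify \eqref{eq:regular}, without its last term, when $A$ is a power of $2$ and $h$ belongs to the net \eqref{eq:net}. For such $h$ the set $Y=\{w>w^*(p_m)\}$ has measure at most $p_m$ and does not depend on the points indexed by $S$. The probability of a failure is therefore at most
\[
N^2\sum_{m\geq1}e^m\binom Nm\big(Cp_m^{1-1/q}\big)^m.
\]
For $m\geq\log^2N$ we have $p_m^{-1/q}\leq e$, so the $m$th term is at most $(e^3Cc_0)^m\leq e^{-m}$ if $c_0$ is small. The other terms are at most $e^{-c\log^3N}$. Finally, the two measures and $\cF$ are symmetric, so Markov's inequality gives the statement about $\Omega_\phi$.
\end{proof}

\subsection{A weight adapted to the configuration}

For $\eta>0$ we regularize \eqref{eq:gauge} by setting
\begin{equation}\label{eq:Psi}
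\Psi_\eta(h)=\log\det(G^h+\eta)+\Lambda(h)+\sum_ih(x_i)=f+\log\sum_S\eta^{|S|}e^{D_h(S)}.
\end{equation}
The second equality is the expansion in principal minors.

\begin{prop}\label{prop:weight}
Fix $\theta\in(0,1]$. There is $\eta(\theta)>0$ such that, for $k$ large and $x\in\Omega_\phi$, some $h\in\cC_{C/\theta}$ satisfies
\[
\|\nabla h\|_2^2\leq C\theta^{-1}(1+\Xi),\qquad\Psi_\eta(h)\leq f+CN\theta^c(1+\Xi)\quad\text{for all }\eta\leq\eta(\theta).
\]
Here $C$ and $c$ do not depend on $\theta$. Moreover,
\begin{equation}\label{eq:crude}
-f\leq CN(1+\Xi)\quad\text{on }\Omega_\phi.
\end{equation}
\end{prop}

\begin{proof}
In the proof $j$ runs over the powers of $2$ up to $N$, and $\theta=j/N$. The given value of $\theta$ may be replaced by one of these, within a factor $2$. By Lemma \ref{lem:fluct}(b) and Markov's inequality, more than half of the orderings satisfy
\begin{equation}\label{eq:ordering}
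\Xi_1(\nu_j)\leq C\theta^{1/2}(1+\Xi)\quad\text{for all such }j.
\end{equation}
The statement is symmetric in the points. So we may assume that $x$ is well ordered and satisfies \eqref{eq:ordering}. By Lemma \ref{lem:fluct}(a), for $h\in\cC_A$ and $\kappa\leq1/A$ we then have
\begin{equation}\label{eq:linear}
|\langle h,\nu_j\rangle|\leq CA\theta+\kappa\|\nabla h\|_2^2+C\kappa^{-1}\theta^{1/2}(1+\Xi).
\end{equation}
The same holds for $\nu$, with $\theta$ replaced by $1$.

\emph{Step 1: balanced bases.} Let
\[
\cR_j=\min_{(t_a)}\Big(-\log\big|\det(t_a(x_i))_{i\leq j}\big|^2+j\int\log\sum_a|t_a|^2\,d\mu\Big),
\]
where $(t_a)$ runs over the bases of $W(S_j)$. The expression is scale invariant, and by \eqref{eq:alpha} it is proper on the bases of determinant one. So the minimum is attained. Testing with an $H_h$-orthonormal basis and using \eqref{eq:bergman}, we get
\begin{equation}\label{eq:Rupper}
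\cR_j\leq D_h(S_j)-N\langle h,\nu_j\rangle+Cj\log(2A),\qquad h\in\cC_A,\ A\geq1.
\end{equation}

For a minimizing basis put $u_j=\log\sum|t_a|^2\in\PSH$. The Euler-Lagrange equation says that $(t_a)$ is orthonormal for $j\int|s|^2e^{-u_j}d\mu$. Let $h\geq u_j$ be given by Lemma \ref{lem:whitney}, for some $A\in[A_1,N]$, and put $\Theta=\int(h-u_j)d\mu$. On $W(S_j)$ the form $H_h$ is at most $\theta^{-1}$ times the form just mentioned. Therefore
\begin{gather}
-\log B^h_{W(S_j)}\leq\log(1/\theta)+h-u_j,\label{eq:Blower}\\
D_h(S_j)\leq\cR_j+j\log(1/\theta)+j\Theta+N\langle h,\nu_j\rangle.\label{eq:Rlower}
\end{gather}

\emph{Step 2: removing points one at a time.} We claim that, for this $h$ and every $S$ disjoint from $S_j$,
\begin{equation}\label{eq:greedy}
D_h(S_j\cup S)-D_h(S_j)\leq|S|\log(1/\theta)+CN\big(\Theta+A(|S|/N)^{1/2}+A\theta^{1/4}\big).
\end{equation}
Remove the elements of $S$ successively, each time choosing one which attains the minimum in \eqref{eq:regular}. All the spaces which occur contain $W(S_j)$. So by \eqref{eq:increment} and \eqref{eq:Blower} the left hand side is at most
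\[
\sum_{m=1}^{|S|}\Big(\log(1/\theta)+(h-u_j)^*(p_m)+C_0A(N/m)^{1/n}\Big).
\]
Since $n\geq2$, the last terms sum to at most $CAN(|S|/N)^{1/2}$. The function $(h-u_j)^*$ is non-negative and decreasing, with integral $\Theta$. So the middle terms with $m\geq\log^2N$ sum to at most $N\Theta/c_0$. For the remaining ones, note that $h-u_j\leq CAk+\sup u_j-u_j$. By \eqref{eq:alpha} they sum to at most
\[
CAk\log^5N\leq CAN^{3/4}\leq CAN\theta^{1/4}.
\]
This proves \eqref{eq:greedy}. In the same way, \eqref{eq:regular} with $j=0$, $S=\{1\}$ and $h=0$ gives
\begin{equation}\label{eq:R1}
\cR_1\leq Ck\log^3N\leq CN^{3/4}.
\end{equation}

\emph{Step 3: the energy bound.} We show that
\begin{equation}\label{eq:energy}
I(u_j)\leq C\big(1+\log(1/\theta)+\Xi\big).
\end{equation}
By \eqref{eq:gauge}, $\Lambda(h)+\sum h(x_i)=f+D_h(S_N)$. By \eqref{eq:Rupper} with the zero weight, and the bound on the principal minors of $G$, we have $f+\cR_j\leq CN$. Apply \eqref{eq:greedy} with $S=S_N\setminus S_j$, and then \eqref{eq:Rlower}. This gives
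\[
\Lambda(h)/N+\int h\,d\mu\leq C\big(\Theta+\log(1/\theta)+A\big)+\langle h,\nu_j-\nu\rangle.
\]
Since $I(u_j)\leq I(h)+\Theta$, it follows from \eqref{eq:coercive}, \eqref{eq:linear} and Lemma \ref{lem:whitney} that
\[
I(u_j)\leq C\big(A^{-1/(n+1)}+\kappa A^2\big)(1+I(u_j))+C\big(\log(1/\theta)+A+\kappa^{-1}(1+\Xi)\big),
\]
with $C$ independent of $A$ and $\kappa$. Take $A$ to be a large constant and then $\kappa$ a small one. The first term is then absorbed by the left hand side, and \eqref{eq:energy} follows.

\emph{Step 4: summing over the scales.} Now let $h$ be the majorant of $u_j$ with $A=A_1\theta^{-1/8}$, and take $\kappa=A^{-3}$. By \eqref{eq:energy}, Lemma \ref{lem:whitney} and \eqref{eq:linear}, the gradient of $h$ obeys the required bound, and each of
\[
\Theta,\qquad A\theta^{1/4},\qquad|\langle h,\nu_j\rangle|,\qquad|\langle h,\nu_{2j}\rangle|
\]
is at most $C\theta^c(1+\Xi)$ (the last one when $2j\leq N$). Combine \eqref{eq:Rupper} for $2j$, \eqref{eq:greedy} for $S=S_{2j}\setminus S_j$, and \eqref{eq:Rlower}. This gives $\cR_{2j}\leq\cR_j+CN\theta^c(1+\Xi)$. Summing the geometric series, starting from \eqref{eq:R1}, we get $\cR_j\leq CN\theta^c(1+\Xi)$. By \eqref{eq:Rlower} the same bound holds for $D_h(S_j)$.

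\emph{Step 5: conclusion.} For arbitrary $S$, \eqref{eq:increment} and \eqref{eq:bergman} give $D_h(S)\leq D_h(S\cup S_j)+Cj\log(2A)$. So by \eqref{eq:greedy} and Step 4,
\[
D_h(S)\leq CN\theta^c(1+\Xi)+CA\sqrt{N|S|}\leq CN\theta^c(1+\Xi)+C\theta^{-2}|S|.
\]
Insert this in \eqref{eq:Psi}. We obtain $\Psi_\eta(h)-f\leq CN\theta^c(1+\Xi)+N\log(1+\eta e^{C/\theta^2})$, which proves the first assertion.

Finally take $\theta$ and $\eta$ to be constants. By \eqref{eq:coercive} and \eqref{eq:linear},
\[
\Psi_\eta(h)\geq N\log\eta-CN+N\langle h,\nu\rangle\geq-CN(1+\Xi).
\]
This proves \eqref{eq:crude}.
\end{proof}

\begin{cor}\label{cor:finite}
The constant $\cn$ is finite.
\end{cor}

\begin{proof}
Under $\mu^{\otimes N}$ the mean of $\Xi$ is bounded, by Lemma \ref{lem:fluct}(c) with $\sigma=1$. By Lemma \ref{lem:regular} and \eqref{eq:crude}, $f\geq-CN$ with probability at least $1/2$. Since $f\leq\log\det(G+\eta)$, Lemma \ref{lem:local}(a) gives $F(\eta)\geq-C$ for all $\eta>0$.
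\end{proof}

\subsection{Removing the weight}

\begin{prop}\label{prop:entropy}
Given $\eps>0$ there are $\sigma\in(0,1]$ and $C_\eps$ such that, for $k$ large, every $\phi\in\cB$ and every probability measure $Q$ on $\Omega_\phi$,
\[
-\frac1N\E_Qf\leq\cn+\eps+\eps k\,\mathsf s(Q)+C_\eps k\,\E_Q\|P_{\sigma k}\nu\|_2^2.
\]
\end{prop}

\begin{proof}
Up to an affine function of $h$, $D_h(S)$ is the logarithm of the determinant of $H_h$ on $W(S)$. By the Andr\'eief identity this determinant is an integral of exponentials of linear functions of $h$. So $D_h(S)$ is convex in $h$, and by \eqref{eq:Psi} so is $\Psi_\eta$.

Let $\Psi'$ be the differential of $\Psi_\eta$ at $0$. We have $|D_g(S)-D_0(S)|\leq2|S|\,\|g\|_\infty$. The mean of $|S|$ for the weights $\eta^{|S|}e^{D_0(S)}$ is $\tr\eta(G+\eta)^{-1}$. Hence
\begin{equation}\label{eq:derivative}
|\Psi'(g)|\leq2\|g\|_\infty\tr\eta(G+\eta)^{-1}\leq4\|g\|_\infty\log\frac{\det(G+2\eta)}{\det(G+\eta)}.
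\end{equation}

We may assume that $\eps$ is small. Choose $T_1\geq1$ with $T_1^{1-n}\leq\eps$. If $\Xi>4T_1$, then $\Xi\leq2\Xi_{T_1}$, and \eqref{eq:crude} gives $-f\leq CN\Xi_{T_1}$.

Suppose that $\Xi\leq4T_1$. By Proposition \ref{prop:weight} there are $A\geq1$ and $\eta_0$, depending only on $\eps$, and a weight $h\in\cC_A$, such that $\|\nabla h\|_2^2\leq A$ and
\begin{equation}\label{eq:start}
\Psi_\eta(h)\leq f+\eps N\quad\text{for all }\eta\leq\eta_0.
\end{equation}
Put $\tau=\eps/A$. Using \eqref{eq:cn} and Corollary \ref{cor:finite}, choose successively
\begin{itemize}
\item $\eta'>0$ with $F(\eta')\leq-\cn+\eps\tau$;
\item $T$ with $T^{1-n}\leq\eps\tau$, so large that Lemma \ref{lem:local}(b) applies with the parameters $\eta'$ and $\eps\tau$;
\item $\eta\leq\min(\eta_0,\eta')$ with $F(2\eta)-F(\eta)\leq\eps\tau/T$.
\end{itemize}
None of these depends on $k$, $\phi$ or $x$. Outside an exceptional event $E$, Lemma \ref{lem:local}(a) and \eqref{eq:derivative} give
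\[
\Psi_\eta(0)\geq-N(\cn+\eps\tau),\qquad|\Psi'(h-P_Th)|\leq CAT\cdot N\eps\tau/T\leq C\eps N.
\]
Let $\zeta=-\tau P_Th$, so that $|\nabla^2\zeta|\leq C\eps$ and $\|\nabla\zeta\|_2^2\leq\eps\tau$. Since $\eta\leq\eta'$, Lemma \ref{lem:local}(b) and Lemma \ref{lem:Lambda}(b) give, after enlarging $E$,
\[
\Psi_\eta(\zeta)\leq N\big(-\cn+C\eps\tau-\tau\langle P_Th,\nu\rangle\big).
\]
By convexity, and Lemma \ref{lem:fluct}(a) with $\kappa=\tau$,
\[
\Psi'(P_Th)\geq-\frac{\Psi_\eta(\zeta)-\Psi_\eta(0)}\tau\geq-CN\big(\eps+\tau^{-1}\Xi_T\big).
\]
By convexity again, $\Psi_\eta(h)\geq\Psi_\eta(0)+\Psi'(h-P_Th)+\Psi'(P_Th)$. Together with \eqref{eq:start} this bounds $f$ from below outside $E$. On $E$ we use \eqref{eq:crude}. In all cases,
\[
-f/N\leq\cn+C\eps+C\Xi_{T_1}+C\tau^{-1}\Xi_T+CT_11_E\quad\text{on }\Omega_\phi,
\]
with $C$ independent of $\eps$.

Since $\mu^{\otimes N}(E)\leq e^{-c'N}$, the entropy inequality gives $Q(E)\leq(\mathsf s(Q)+1/N)/c'$. Take expectations and apply \eqref{eq:EXi} with $\sigma=\eps\tau$. For large $k$ this proves the proposition with $C\eps$ in place of $\eps$.
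\end{proof}

\section{Conclusion of the proof of Theorem \ref{thm:main}}

For $\phi\in\cK_\beta$ we have $\lambda_\phi=\mu$ and $\beta\cE(\phi)=\inf\cM_\beta$. So Lemma \ref{lem:change} gives
\begin{equation}\label{eq:reduction}
-\frac1N\log\cZ_N(\beta)=\inf\cM_\beta-\frac\beta k\big(\log N+\cA(\phi)+o(1)\big)-\frac1N\log\int e^{\beta f/k}d\mu^{\otimes N}.
\end{equation}
Fix a small $\eps>0$. By \eqref{eq:cn} and Lemma \ref{lem:local}(a),
\begin{equation}\label{eq:upper}
f\leq N(-\cn+\eps)\quad\text{outside an exceptional event.}
\end{equation}

\subsection{The case $\beta>0$}

By \eqref{eq:upper} and $f\leq CN$, the integral in \eqref{eq:reduction} is at most $2e^{\beta N(-\cn+\eps)/k}$. For the converse let $Q$ be $\mu^{\otimes N}$ conditioned on $\Omega_\phi$, so that $\mathsf s(Q)\leq1/N$. The kernel of $P_{\sigma k}$ is bounded in terms of $\sigma$, and $k/N\to0$. So Proposition \ref{prop:entropy} and \eqref{eq:hoeffding} give $\E_Qf\geq-N(\cn+2\eps)$. By Jensen's inequality the integral is at least $\frac12e^{-\beta N(\cn+2\eps)/k}$. This proves the theorem for $\beta>0$.

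\subsection{The case $\beta=-\gamma<0$}

By \eqref{eq:upper} the integral in \eqref{eq:reduction} is at least $\frac12e^{\gamma N(\cn-\eps)/k}$. Choosing $\phi$ to minimize $\cA$ on $\cK_\beta$, we get the required upper bound on the free energy.

For the lower bound we adapt $\phi$ to finitely many moments of $\delta_N$. Let $\sigma$ and $C_\eps$ be as in Proposition \ref{prop:entropy}. The functions $p_{\phi,y}$ defined by $P_{\sigma k}\nu(y)=\langle p_{\phi,y},\nu\rangle$ are the unscaled heat kernels at time $\sigma$. For $\phi\in\cB$ and $y\in X$ they form a precompact subset of $C^0(X)$, independent of $k$.

Let $\phi_*\in\cK_\beta$, and let $\chi_1,\dots,\chi_d$ be the first $d$ non-constant eigenfunctions of $\Delta_*=\tr_{dd^c\phi_*}dd^c$. Choose $d$ so large that the remaining non-zero eigenvalues of $-\Delta_*$ exceed $\gamma$, and that every $p_{\phi,y}$ is uniformly within $(\eps/C_\eps)^{1/2}$ of the span of $1,\chi_1,\dots,\chi_d$. For $b\in\mathbb R^d$ consider the following equations for $(\phi,a)$:
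\begin{equation}\label{eq:LS}
\log\frac{MA(\phi)}{\lambda_\phi}=\sum_{i=1}^da_i\chi_i,\qquad\int\chi_i\,MA(\phi)=b_i.
\end{equation}
For $b=0$ they are solved by $(\phi_*,0)$. The linearization there is
\[
(\dot\phi,\dot a)\mapsto\Big((\Delta_*+\gamma)\dot\phi-\sum\dot a_i\chi_i,\ \Big(\int\chi_i\,\Delta_*\dot\phi\;MA(\phi_*)\Big)_{i}\Big).
\]
This operator is Fredholm of index zero, and expanding in eigenfunctions shows that it is injective. The implicit function theorem in H\"older spaces gives solutions $(\phi_b,a_b)$ for $b$ in a neighbourhood $U$ of $0$, and they are smooth by elliptic regularity. Shrink $U$ so that $\phi_b\in\cB$, $|a_b|\leq1$ and $\cA(\phi_b)\geq\min_{\cK_\beta}\cA-\eps$.

The probability measures whose moments against $(\chi_i)$ lie in $U$ form a weak neighbourhood of $MA(\phi_*)$. Finitely many such neighbourhoods cover $MA(\cK_\beta)$. Divide each $U$ into $O(N^d)$ sets of diameter at most $1/N$. By Proposition \ref{prop:leading} and Lemma \ref{lem:regular}, for each large $k$ there is a metric $\phi=\phi_b$, from one of these finitely many families, such that the event
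\[
E=\Omega_\phi\cap\big\{|\langle\chi_i,\nu\rangle|\leq1/N\text{ for }i\leq d\big\}
\]
has $\mu^{(N)}_\beta(E)\geq N^{-d-1}$. By \eqref{eq:LS}, on $E$ we have $\lambda_\phi^{\otimes N}=e^{-N\Ent(\mu|\lambda_\phi)+O(1)}\mu^{\otimes N}$. Since $\log N=o(N/k)$, Lemma \ref{lem:change} gives
\begin{equation}\label{eq:last}
-\frac1N\log\cZ_N(\beta)\geq\cM_\beta(\phi)+\frac\gamma k\big(\log N+\cA(\phi)-o(1)\big)-\frac1N\log\int_Ee^{-\gamma f/k}d\mu^{\otimes N}.
\end{equation}

Let $Q$ be the probability measure proportional to $1_Ee^{-\gamma f/k}\mu^{\otimes N}$. Its entropy is finite, since $f$ is bounded on $\Omega_\phi$ by \eqref{eq:crude}. By the choice of $d$, the definition of $E$, and \eqref{eq:hoeffding},
\[
C_\eps\,\E_Q\|P_{\sigma k}\nu\|_2^2\leq C\eps\,\mathsf s(Q)+O(1/N).
\]
Proposition \ref{prop:entropy} therefore gives
\[
\frac1N\log\int_Ee^{-\gamma f/k}d\mu^{\otimes N}=-\frac\gamma{kN}\E_Qf-\mathsf s(Q)\leq\frac\gamma k(\cn+2\eps)+(C\gamma\eps-1)\,\mathsf s(Q).
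\]
The last term is non-positive when $\eps$ is small. Insert this in \eqref{eq:last} and use $\cM_\beta(\phi)\geq\inf\cM_\beta$. For large $k$ we obtain
\[
-\frac1N\log\cZ_N(\beta)\geq\inf\cM_\beta+\frac\gamma k\Big(\log N-\cn+\min_{\cK_\beta}\cA-4\eps\Big).
\]
As $\eps$ is arbitrary, the proof of Theorem \ref{thm:main} is complete.\qed

\end{document}
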